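# Feller's test for rough stochastic Volterra equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient integral test for a one-dimensional stochastic Volterra equation with fractional kernel $t^{H-1/2}$, $0<H<1/2$, to reach a finite or infinite boundary of its state space. The diffusion coefficient is regularly varying at the boundary, and the drift has linear growth and does not point outward. For $\sigma(x)=\nu x^\gamma$, the solution stays in $(0,\infty)$ forever if and only if $\frac1{1+2H}\le\gamma\le\frac1{1-2H}$. In particular, rough noise alone can cause explosion. We also deduce pathwise uniqueness for the power coefficient at the critical exponent $\frac1{1+2H}$, as conjectured by Huber.

## 1. Results

Fix $H\in(0,\frac12)$ and put $\alpha=H+\frac12$ and $K(t)=t^{\alpha-1}/\Gamma(\alpha)$. Let $I=(e_-,e_+)$ with $-\infty\le e_-<e_+\le\infty$, and let $x_0\in I$. We study

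$$X_t=x_0+\int_0^tK(t-r)\,b(X_r)\,dr+\int_0^tK(t-r)\,\sigma(X_r)\,dW_r,\qquad t<S. \tag{1.1}$$

A *solution* is a continuous adapted $I$-valued process on $[0,S)$ that satisfies (1.1) and, on $\{S<\infty\}$, leaves every compact subset of $I$ before the stopping time $S$. Weak solutions are allowed, and uniqueness is not assumed.

Near an endpoint $e$, write $d(x)=|x-e|$ if $e$ is finite and $d(x)=|x|$ otherwise. We assume the following.

- **(A1)** The functions $b,\sigma$ are Borel, and $|b(x)|\le C(1+|x|)$. The function $\sigma$ is bounded on bounded subsets of $I$ and has a positive lower bound on each compact subset.
- **(A2)** If $e_-$ is finite, then $\liminf_{x\downarrow e_-}b(x)\ge0$. If $e_+$ is finite, then $\limsup_{x\uparrow e_+}b(x)\le0$.
- **(A3)** Near each endpoint, $\sigma$ lies between two positive multiples of $d^\gamma\ell(d)$, where $\ell$ is monotone and slowly varying. Both $\gamma$ and $\ell$ may depend on the endpoint.

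The noise needs a time of order $\tau(x)=(d(x)/\sigma(x))^{1/H}$ to move the solution a distance $d(x)$. Integrating over a one-sided neighbourhood of $e$, define

$$
\Phi(e)=\int\Big(\frac{\tau(x)^\alpha}{d(x)}\Big)^{\alpha}\frac{dx}{d(x)}\quad(e\text{ finite}),\qquad\qquad
\Phi(e)=\int\tau(x)^{1-\alpha}\,dx\quad(e=\pm\infty).
$$

**Theorem 1.** *Assume (A1)–(A3). Let $X$ be any solution and $e$ an endpoint of $I$.*

*(a) If $\Phi(e)=\infty$, then almost surely on $\{S<\infty\}$, $e$ is not a limit point of $X_t$ as $t\uparrow S$.*

*(b) If $\Phi(e)<\infty$, then $\mathbb P(S\le T,\ \lim_{t\uparrow S}X_t=e)>0$ for every $T>0$.*

*In particular,*
$$\mathbb P(S=\infty)=1\iff\Phi(e_-)=\Phi(e_+)=\infty .$$

The test involves neither $b$ nor $x_0$. Evaluating the integrals gives the following.

**Corollary 2.** *Assume (A1)–(A3) with $I=(0,\infty)$.*

| Behaviour of $\sigma$ | Event | Has positive probability if and only if |
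|---|---|---|
| $x^\gamma$ near $0$ | hitting $0$ | $\gamma<\frac1{1+2H}$ |
| $x^{1/(1+2H)}\log^p(1/x)$ near $0$ | hitting $0$ | $p>\frac{4H}{(1+2H)^2}$ |
| $x^\gamma$ near $\infty$ | explosion | $\gamma>\frac1{1-2H}$ |
| $x^{1/(1-2H)}\log^px$ near $\infty$ | explosion | $p>\frac{2H}{1-2H}$ |

Similarly, the rough Jacobi process reaches each end of its interval with positive probability, whatever its parameters.

**Corollary 3.** *Let $b$ be Lipschitz on $\mathbb R$ with $b(0)\ge0$, and let $\sigma(x)=\nu(x^+)^\gamma$ with $\nu>0$ and $\frac1{1+2H}\le\gamma\le\frac1{1-2H}$. For every $x_0\ge0$, pathwise uniqueness holds among continuous real-valued solutions of (1.1) on $[0,\infty)$. For $x_0>0$ there is a global, strictly positive strong solution.*

### Previous work and what is new

For $K\equiv1$ the problem is solved by Feller's test [4]. Bondi and Pulido [2] gave a necessary condition and a sufficient condition for a class of $C^1$ kernels. They left singular kernels open, and described explosion for the fractional kernel with multiplicative noise as apparently completely open.

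For singular kernels, the strongest results I know show that zero is reached in particular models. Friesen, Gerhold and Wiedermann [5] and Bourdon and Jeannin [3] proved that the rough square-root process has an atom at zero. Xiong and Zheng [12, Corollary 3.6] obtained an atom for affine drift and $\sigma=\nu x^\gamma$ with $\gamma<\frac1{1+2H}$. Thus the "if" half of the first row of the table was known for these models. To my knowledge, its converse, the explosion threshold and both integral tests are new.

The explosion threshold is an analogue of the exponent $3/2$ for the stochastic heat equation (Mueller [7], with the critical case due to Salins [11]). It has no counterpart for one-dimensional Itô diffusions, which cannot explode without drift.

Pathwise uniqueness was proved for Hölder exponents above $\frac1{1+2H}$ by Mytnik and Salisbury [9] and Prömel and Scheffels [10]. It fails for power coefficients below that exponent, by Xiong and Zheng [12] and Huber [6]. Huber conjectured that it holds for the power coefficient at the exponent itself [6, §1.3]. Corollary 3 proves this.

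We do not treat superlinear drifts or other kernels.

### Method

The forward curve of $X$ is an average of its past. Near a finite boundary, every time scale therefore adds to an inward drift created by the memory, and $\Phi(e)$ decides whether these contributions can stay bounded. At infinity, each doubling of the height uses a certain amount of a nonnegative mass, and $\Phi(e)$ is the total mass needed to explode.

The resolvent representation of the forward curve is in the spirit of [1]. Controlling quadratic variation through a nonnegative mass is an idea from the work of Mueller and Salins. The improvement of Hölder regularity near a zero comes from [8, 9]. A Girsanov tube argument similar to Lemma 5 appears in [6].

## 2. Tools

We write $\mathbb E_s,\mathbb P_s$ for conditioning on $\mathcal F_s$. Positive constants $c,C$ may change from line to line. We use standard stochastic calculus, local existence and uniqueness for locally Lipschitz coefficients (Picard iteration and truncation, see [13]), and Potter's bound. The latter says that, near the relevant endpoint, a slowly varying function satisfies $\ell(x)/\ell(y)\le C_\varepsilon\max(x/y,y/x)^\varepsilon$ for each $\varepsilon>0$.

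A *Volterra process* is a continuous adapted process on a stochastic interval $[0,\zeta)$ of the form

$$X_t=x_0+\int_0^tK(t-r)\,dZ_r,\qquad Z_t=\int_0^tb_r\,dr+N_t,\qquad N_t=\int_0^t\sigma_r\,dW_r .$$

Here $b_r,\sigma_r$ are progressive, and there are stopping times $\zeta_n\uparrow\zeta$ such that $X,b,\sigma$ are bounded on each $[0,\zeta_n)$. Put $A=\langle N\rangle$. By the Dambis–Dubins–Schwarz theorem, $N=\beta\circ A$ for a Brownian motion $\beta$.

For $t<0$ we set $X_t=x_0$ and $Z_t=N_t=0$. We call $X$ *positive* if $X>0$ on $(-\infty,\zeta)$. *Killing* $X$ means replacing $\zeta$ by a smaller stopping time.

### The forward curve

For $t<\zeta$ and $u\ge0$ let
$$g_t(u)=x_0+\int_{-\infty}^tK(t+u-r)\,dZ_r ,$$
so that $g_t(0)=X_t$. Put $L(r)=r^{-\alpha}/\Gamma(1-\alpha)$, so that $K*L=1$, and for $u>0$ put
$$\pi_u(r)=K(u)L(r)\frac u{u+r}.$$
This is a decreasing probability density on $(0,\infty)$. The beta integral
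$$\int_0^1x^{a-1}(1-x)^{a'-1}(1+cx)^{-a-a'}dx=\mathrm B(a,a')(1+c)^{-a}$$
gives $\pi_u*K=K(u+\cdot)$ and $\pi_u(r)=\int_0^uK(u-v)|L'(v+r)|\,dv$. By the stochastic Fubini theorem,

$$g_t(u)=\int_0^\infty\pi_u(r)X_{t-r}\,dr=(K*F_t)(u),\qquad F_t(u):=\int_0^\infty|L'(u+r)|X_{t-r}\,dr. \tag{2.1}$$

In particular $g$ is jointly continuous, and $g_t$ lies between the infimum and the supremum of $X$ on $(-\infty,t]$. Define the *mass at scale $u$* by
$$M_t(u)=\frac{g_t(u)}{K(u)}=\int_0^\infty\frac u{u+r}L(r)X_{t-r}\,dr .$$

If $X$ is positive, these formulas show that

$$M_t(u)\text{ is nondecreasing in }u,\qquad u^{-\alpha}g_t(u)\text{ is nonincreasing in }u,\qquad\int_0^uF_t\le M_t(u). \tag{2.2}$$

The last inequality uses $L(r)-L(r+u)\le L(r)u/(u+r)$. Keeping only the contribution of negative times gives

$$M_t(u)\ge c_T\,x_0\,u\qquad(t\le T,\ u\le1). \tag{2.3}$$

For fixed $u>0$, the process $g_t(u)$ is a semimartingale:

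$$dg_t(u)=g_t'(u)\,dt+K(u)\,dZ_t, \tag{2.4}$$

where the prime denotes $\partial_u$. With $K_1(t)=\int_0^tK$, we have for $s+w<\zeta$

$$\int_s^{s+w}X_t\,dt=\int_0^wg_s(u)\,du+\int_s^{s+w}K_1(s+w-r)\,dZ_r. \tag{2.5}$$

Finally, let $X$ be positive and let $s\le\rho\le(s+5w)\wedge\zeta$ be stopping times. If $\sigma$ is bounded and $|b|\le\bar b$ on $[s,\rho)$, then

$$\mathbb E_sM_\rho(w)\le C\big(M_s(w)+\bar b\,w\big). \tag{2.6}$$

Indeed, $M_\rho(w)\le g_\rho(s+6w-\rho)/K(6w)$ by (2.2). By optional stopping, the numerator has conditional mean at most $g_s(6w)+C\bar bw^\alpha\le6^\alpha g_s(w)+C\bar bw^\alpha$.

### Five lemmas

Let $\eta\in(1-\alpha,\frac12)$ and $\kappa=\eta+\alpha-1>0$. Hölder constants below refer to the exponent $\eta$. Set
$$\Delta(s,\rho)=\sup\big\{|g_t(u)-g_s(t-s+u)|:\ s\le t<\rho,\ u\ge0\big\}.$$

**Lemma 4.** *Let $s\le\rho\le(s+w)\wedge\zeta$.*

*(a) If $N$ has Hölder constant $\Xi$ and $|b|\le\bar b$ on $[s,\rho)$, then $\Delta(s,\rho)\le C(\Xi w^\kappa+\bar bw^\alpha)$. If $Z$ has Hölder constant $\Xi$ there, then $\Delta(s,\rho)\le C\Xi w^\kappa$.*

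*(b) If $s,\rho$ are stopping times and $|b|\le\bar b$, $|\sigma|\le\bar\sigma$ on $[s,\rho)$, then $\mathbb E_s\Delta(s,\rho)\le C(\bar\sigma w^H+\bar bw^\alpha)$.*

*Proof.* Integration by parts gives

$$\int_s^tK(t+u-r)\,dZ_r=K(t+u-s)(Z_t-Z_s)+\int_s^t|K'(t+u-r)|(Z_t-Z_r)\,dr, \tag{2.7}$$

first for $u>0$ and then in the limit for $u=0$. The same holds for $N$. This proves (a). In (b), the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion give $\mathbb E_s\Xi\le C\bar\sigma w^{1/2-\eta}$ for the Hölder constant of $N$. ∎

By (2.7), the limit $X_{\zeta-}$ exists whenever $\zeta<\infty$ and $b,\sigma$ are bounded along the path.

**Lemma 5 (support).** *Let $X$ solve (1.1) under (A1), and let $f\in C^1([0,T];I)$ with $f(0)=x_0$. Then $\mathbb P(S>T,\ \sup_{[0,T]}|X-f|<\varepsilon)>0$ for all $\varepsilon>0$.*

*Proof.* We may assume that the closed $\varepsilon$-tube around $f$ lies in $I$. Let $\rho$ be the minimum of $T$ and the first time $|X-f|=\varepsilon$. The function $z=L*(f-x_0)$ has a bounded derivative, and $U=Z-z=L*(X-f)$ is bounded on $[0,\rho]$.

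By Girsanov's theorem, for each $\lambda>0$ there is an equivalent measure $\mathbb Q$ under which $dU=-\lambda U\,dt+d\tilde N$ on $[0,\rho]$. Here $\tilde N$ is a martingale with $d\langle\tilde N\rangle=\sigma(X)^2dt$. Its Hölder constant $\Xi$ on $[0,\rho]$ satisfies $\mathbb E_{\mathbb Q}\Xi\le C$, uniformly in $\lambda$. Since
$$U_t=\int_0^\infty\lambda e^{-\lambda r}(\tilde N_t-\tilde N_{t-r})\,dr,$$
we have $|U_t-U_{t'}|\le2\Xi\min(|t-t'|,1/\lambda)^\eta$. Applying (2.7) to $X-f=K*dU$ gives $\sup_{[0,\rho]}|X-f|\le C\Xi\lambda^{-\kappa}$. Take $\lambda$ large. ∎

**Lemma 6 (finite mass).** *Let $X$ be positive, with $|b_t|\le C(a+X_t)$ for a constant $a\ge0$. Then*
$$\mathbb E[X_t1_{t<\zeta}]\le C_T(x_0+a)\quad(t\le T),\qquad N_t\ge-C_Tx_0-\int_0^t|b_r|\,dr\quad(t<T\wedge\zeta).$$
*Almost surely on $\{\zeta<\infty\}$, we have $A_\zeta<\infty$ and $\int_0^1r^{-\alpha}X_{\zeta-r}\,dr<\infty$.*

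*Proof.* Since $g\ge0$,
$$X_t1_{t<\zeta_n}\le x_0+\int_0^{t\wedge\zeta_n}K(t-r)\,dZ_r .$$
Take expectations, apply Gronwall's lemma for weakly singular kernels, and let $n\to\infty$. This gives the first bound. The second follows from
$$0\le\int_0^tL(t-r)X_r\,dr=x_0\int_0^tL+Z_t .$$
On $\{\zeta<\infty\}$, the two bounds show that $\int_0^\zeta|b|<\infty$ and that $N=\beta\circ A$ is bounded below. Hence $A_\zeta<\infty$ and $Z$ is bounded. Fatou's lemma in the last display gives the final claim. ∎

For $t\le\zeta$ define
$$\bar g_t(u)=\int_0^\infty\frac{u^\alpha}{(u+r)^{1+\alpha}}X_{t-r}\,dr .$$
If $X$ is positive and $t<\zeta$, then $\bar g_t(u)\le Cg_t(u)$.

**Lemma 7 (a pathwise Harnack inequality).** *There are constants $C_*,C^*,c^*$, depending only on $H$ and $\eta$, such that the following hold for positive $X$.*

*(a) For finite $t\le\zeta$ and $u>0$, there is $s\in[t-2u,t-u]$ with $g_s\le C_*\bar g_t(u)$ on $[0,4u]$.*

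*(b) Let $t<\zeta$, $u_0>0$, $y\ge1$ and $X_t\le y$. Suppose that $Z$ has Hölder constant at most $c^*u_0^{-\kappa}$ on every subinterval of $[t-3u_0,t+u_0]\cap(-\infty,\zeta)$ on which $X\le C^*y$. Then $g_{t-u_0}(u_0)\le2y$, and $X\le C^*y$ on $[t,t+u_0]\cap(-\infty,\zeta)$.*

*Proof.* (a) Split the past in (2.1) at time $t-3u$. Since $\pi_v$ is a decreasing probability density, the recent part contributes to $g_s(v)$ at most the one-sided Hardy–Littlewood maximal function of $X1_{[t-3u,t)}$ at $s$. By the weak $(1,1)$ inequality, for some $s\in[t-2u,t-u]$ this is at most $Cu^{-1}\int_{t-3u}^tX\le C\bar g_t(u)$. For the older part, if $r<t-3u$ and $v\le4u$, then
$$\pi_v(s-r)\le Cu^\alpha(s-r)^{-1-\alpha}\le Cu^\alpha(u+t-r)^{-1-\alpha}.$$

(b) The function $G(u)=g_{t-u}(u)$ is continuous, and $G(0)\le y$. Suppose that $0<u\le u_0$ and $G(u)\le2y$. By (a) at time $t-u$, there is $s\in[t-3u,t-2u]$ with $g_s\le C'y$ on $[0,4u]$. Put $C^*=C'+1$.

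Let $t'\le t+u$, $t'<\zeta$, and suppose that $X\le C^*y$ on $[s,t']$. If $c^*$ is small, Lemma 4(a) gives $X_{t'}\le C'y+\frac12$. By continuity, $X\le C^*y$ on all of $[s,t+u]\cap(-\infty,\zeta)$. Lemma 4(a) on $[t-u,t]$ then gives $G(u)\le X_t+\frac12<2y$.

So $G$ never reaches $2y$ on $[0,u_0]$, and we may take $u=u_0$ above. ∎

**Lemma 8.** *Let $X$ solve (1.1) under (A1). Almost surely on $\{S<\infty,\ \inf X>-\infty\}$, $X_t$ converges to an endpoint of $I$ as $t\uparrow S$.*

*Proof.* If the path is bounded, so are the coefficients. The limit then exists, and it is an endpoint by the definition of $S$.

For unbounded paths, add a large integer to $X$ and kill it at zero. This reduces the claim to positive $X$. By Lemma 6, $A_S<\infty$, so $\beta$ is Hölder on $[0,A_S]$. Hence for each $y\ge1$ there is a random $u_0>0$ such that the condition on $Z$ in Lemma 7(b) holds for all $t<S$. If $X_t\le y$ for some $t>S-u_0$, the path would be bounded. Thus $X_t\to\infty$. ∎

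### Reduction to the critical exponents

Put $q=1/(1-\alpha)>2$. The critical exponents are $\frac1{1+2H}=\frac1{2\alpha}$ and $\frac1{1-2H}=\frac q2$. Direct substitution gives

$$
\begin{aligned}
\sigma(x)&=x^{1/(2\alpha)}\ell(x): &\Phi(0)&=\int_{0}\ell(x)^{-\alpha^2/H}\,\frac{dx}x,\\
\sigma(x)&=x^{q/2}\ell(x): &\Phi(\infty)&=\int^\infty\ell(x)^{-(1-\alpha)/H}\,\frac{dx}x .
\end{aligned}\tag{2.8}
$$

By (A3), if $\Phi(e)=\infty$, then $\sigma$ has a majorant of the form (2.8) with divergent integral. If $\Phi(e)<\infty$, then it has a minorant of this form with convergent integral. In both cases $\ell$ can be taken slowly varying, and nondecreasing as $x$ approaches the endpoint. It suffices to use a constant, a multiple of the function in (A3), or a multiple of a large power of the logarithm.

## 3. A finite boundary with divergent integral

**Proposition 9.** *Let $X$ be a bounded positive Volterra process with bounded drift. Suppose that for each $\delta>0$ there is $C_\delta$ with $b_t\ge-\delta-C_\delta X_t$. Suppose also that*
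$$|\sigma_t|\le X_t^{1/(2\alpha)}\ell(X_t),\qquad\int_0^1\ell(x)^{-\alpha^2/H}\,\frac{dx}x=\infty,$$
*where $\ell:(0,\infty)\to[1,\infty)$ is nonincreasing and slowly varying at $0$. Then $\mathbb P(\zeta<\infty,\ X_{\zeta-}=0)=0$.*

*Proof.* Fix $T$, let $\Omega_0=\{\zeta\le T,\ X_{\zeta-}=0\}$, and put $\Lambda(w)=\ell(w^\alpha)^{\alpha/H}$.

**Step 1: a lower bound for $\int X$.** Let $0\le s\le T$ and $w\le1$. On $\{s<\zeta\}$ put
$$M=M_s(w),\qquad\vartheta=\min\{w,\,M/\Lambda(w)\},\qquad y=\varepsilon M\vartheta^\alpha .$$
Call $[s,s+w]$ *thin* if $\zeta>s+w$ and $\int_s^{s+w}X<y$. We claim that for small $\varepsilon$, uniformly in $s$ and $w$,

$$\mathbb P_s\big([s,s+w]\text{ is thin}\big)\le C\varepsilon^{2H}. \tag{3.1}$$

Let $h=M\vartheta^{\alpha-1}$. By (2.3), $M\ge cw$, so $h\ge cw^\alpha$. Therefore
$$\ell(h)\le C\ell(w^\alpha)\le C(M/\vartheta)^{H/\alpha}=Ch^{H/\alpha}\vartheta^{-H},$$
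that is, $h^{1/\alpha}\ell(h)^2\le Ch^2\vartheta^{-2H}$. Since $1<1/\alpha<2$, Potter's bound and the monotonicity of $\ell$ give

$$\sigma_t^2\le C\vartheta^{-2H}(hX_t+X_t^2). \tag{3.2}$$

Let $\rho=(s+w)\wedge\zeta\wedge\inf\{t\ge s:\int_s^tX\ge y\}$, and let $a=\mathbb E_s[A_\rho-A_s]$, which is finite. By (2.1), on $[s,\rho)$ we have $X=K*dU$, where
$$dU_r=1_{[s,\rho)}(r)\big[(F_s(r-s)+b_r)\,dr+dN_r\big].$$
By (2.2) and $w\le CM$, the drift part of $U$ has total variation at most $CM$.

Put $u=\varepsilon\vartheta$ and $\chi=u^{-1}1_{[0,u]}$. On $[s,\rho)$ write
$$X=\chi*(X1_{[s,\rho)})+(K-\chi*K)*dU .$$
By scaling, $\|K-\chi*K\|_{L^2(0,\infty)}^2=Cu^{2H}$ with $C<\infty$. Young's inequality and the Itô isometry give
$$\mathbb E_s\int_s^\rho X^2\le C\big(y^2/u+u^{2H}(M^2+a)\big).$$
Insert this in (3.2), and note that $\vartheta^{-2H}hy=\vartheta^{-2H}y^2/u=\varepsilon M^2$. We obtain $a\le C\varepsilon M^2+C\varepsilon^{2H}(M^2+a)$. Hence $a\le C\varepsilon^{2H}M^2$ for small $\varepsilon$.

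By (2.2), $\int_0^wg_s\ge wg_s(w)/2=c_1w^\alpha M$. If the interval is thin, then $\rho=s+w$, and (2.5) gives
$$\int_s^\rho K_1(s+w-r)\,dN_r\le y-c_1w^\alpha M+Cw^\alpha(\delta w+C_\delta y).$$
Since $w\le CM$ and $y\le\varepsilon w^\alpha M$, the right side is at most $-c_1w^\alpha M/2$ if first $\delta$ and then $\varepsilon$ are small. The left side has conditional second moment at most $Cw^{2\alpha}a$. Chebyshev's inequality proves (3.1).

**Step 2: few intervals are thin.** Put $w_k=4^{-k}$. For $0\le t\le T$ let $t_k=w_k\lfloor t/w_k\rfloor$ and
$$J_k(t)=[t_k-2w_k,\ t_k-w_k]\subset(t-3w_k,\ t-w_k].$$
These intervals are disjoint and move to the right as $k$ increases. Intervals starting before time $0$ are not counted as thin.

Fix $\varepsilon$ so that the bound in (3.1) is at most $2^{-12}$. The family $(J_k(t))_{n\le k<2n}$ takes at most $(T+1)16^n$ values as $t$ varies. By successive conditioning, the probability that some such family has at least $n/2$ thin members is at most $(T+1)16^n\,2^n\,2^{-6n}$. By Borel–Cantelli, almost surely on $\Omega_0$, for all large $n$ at least $n/2$ of the intervals $J_k:=J_k(\zeta)$, $n\le k<2n$, are not thin.

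**Step 3: regularity at a zero.** Work on $\Omega_0$, with random constants, and put $\omega(u)=\sup_{[\zeta-u,\zeta)}X$. We claim that

$$\omega(u)=O(u^\xi)\quad\text{as }u\downarrow0,\text{ for every }\xi<\alpha. \tag{3.3}$$

Let $0<\gamma'<1/(2\alpha)$ and $s=\zeta-2u$. Since $|\sigma_t|\le CX_t^{\gamma'}$, the Hölder constant of $N=\beta\circ A$ on $[s,\zeta)$ is at most $C\omega(2u)^{2\eta\gamma'}$. Since $X_{\zeta-}=0$, we have $g_s(2u)\le\Delta(s,\zeta)$. By (2.2), $g_s\le2g_s(2u)$ on $[u,2u]$. Lemma 4(a) now gives
$$\omega(u)\le3\Delta(s,\zeta)\le C\big(\omega(2u)^{2\eta\gamma'}u^\kappa+u^\alpha\big).$$
Iterating from $\omega=O(1)$ gives $\omega(u)=O(u^\xi)$ for all $\xi<\kappa/(1-2\eta\gamma')$. This bound increases to $\alpha$ as $\eta\uparrow\frac12$ and $\gamma'\uparrow\frac1{2\alpha}$, which proves (3.3).

**Step 4: the memory grows too fast.** On $\Omega_0$ define the nondecreasing sequence
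$$B_k=1+\sum_{0\le j<k}w_j^{-1-\alpha}\int_{J_j}X .$$
By (3.3), $\log B_k=o(k)$. Put $\Lambda_k=\Lambda(w_k)$. This sequence is nondecreasing, and $\sum_k\Lambda_k^{-\alpha}=\infty$.

Let $s$ be the left endpoint of $J_k$. Each $J_j$ with $j<k$ lies in $[s-3w_j,s]$. The formula for $M_s$ and (2.3) therefore give $M_s(w_k)\ge cw_kB_k$. So if $k$ is large and $J_k$ is not thin,
$$B_{k+1}\ge B_k\big(1+c_2\min\{1,B_k/\Lambda_k\}^\alpha\big),$$
with a fixed $c_2\in(0,1]$.

Since $\log B_{2n}=o(n)$, only $o(n)$ of the non-thin indices in $[n,2n)$ can have $B_k\ge\Lambda_k$. Each of the other non-thin indices satisfies $B_k^{-\alpha}-B_{k+1}^{-\alpha}\ge c\Lambda_k^{-\alpha}$. By Step 2, for all large $n$,
$$B_n^{-\alpha}-B_{2n}^{-\alpha}\ge c\,n\,\Lambda_{2n}^{-\alpha}.$$
Sum over $n=2^i$. The left sides have sum at most $1$, while the right sides have infinite sum by Cauchy condensation. Hence $\mathbb P(\Omega_0)=0$. ∎

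## 4. A finite boundary with convergent integral

**Proposition 10.** *Under (A1)–(A3), if $e_-=0$ and $\Phi(0)<\infty$, then $\mathbb P(S\le T,\ X_{S-}=0)>0$ for every $T>0$.*

*Proof.* Fix $R\in(x_0,e_+)$, and let $\zeta$ be the minimum of $S$ and the hitting time of $R$. The coefficients are bounded on $[0,\zeta)$. Choose a minorant $\underline\sigma(x)=x^{1/(2\alpha)}\ell(x)$ of $\sigma$ on $(0,R]$ as in (2.8). In this proof put
$$\tau(h)=(h/\underline\sigma(h))^{1/H},\qquad m(h)=h\,\tau(h)^{1-\alpha}.$$
Then $m$ is regularly varying with index $1/\alpha$, and $\tau(h)/m(h)=\ell(h)^{-\alpha/H}\to0$ as $h\downarrow0$.

**Step 1: an upper bound for $\int X$.** We show that for each $B>0$ there is $C_B$ with the following property. Let $h$ be small, $w=m(h)$ and $\tau=\tau(h)$, and let $s$ be a bounded stopping time. Then

$$\mathbb P_s\Big(\int_s^{(s+5w)\wedge\zeta}X>C_Bw\tau^\alpha\Big)\le\frac14\qquad\text{on }\{s<\zeta,\ g_s(w)\le Bw^\alpha\}. \tag{4.1}$$

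Let $u=D\tau$, where $D$ is a large constant and $h$ is so small that $u\le w$. Constants $C$ in this step do not depend on $D$. Put
$$Y_t=g_t(u),\qquad\rho=(s+5w)\wedge\zeta\wedge\inf\{t\ge s:Y_t\ge h\}.$$
On the event in (4.1) we have $M_s(5w)\le Cw$. By (2.2) and (2.6),

$$\mathbb P_s(Y_\rho\ge h)\le CK(u)w/h=CD^{\alpha-1}. \tag{4.2}$$

In (2.1), separate the times before $s$ from those after $s$, and use $\pi_u\le Cu^\alpha|L'|$ for the former. This gives

$$\int_s^\rho Y\le\int_s^\rho X+Cu^\alpha\int_0^{5w}F_s\le\int_s^\rho X+Cu^\alpha w. \tag{4.3}$$

Let $\theta=1/\alpha-1\in(0,1)$. Define $f$ on $[0,h]$ by $f(0)=0$ and $f'(y)=1-(y/h)^{1-\theta}$. Then $0\le f'\le1$ and $f''(y)=-(1-\theta)h^{-1}(h/y)^\theta$. For $0<y\le h$ and $y/2\le x\le R$, Potter's bound and the monotonicity of $\ell$ give
$$\frac{\sigma(x)^2}x\ge c\,\frac{\underline\sigma(y)^2}y\ge c\Big(\frac yh\Big)^\theta h\,\tau^{-2H}.$$
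Consequently

$$x\le y/2+C\tau^{2H}|f''(y)|\,\sigma(x)^2\qquad(0<x\le R,\ 0<y\le h). \tag{4.4}$$

We may assume $Y_s<h$, since otherwise $\rho=s$. By (2.3), $Y$ is bounded away from zero, so we can apply Itô's formula to $f(Y)$ using (2.4). By (2.2), $g_t'(u)\le\alpha Y_t/u$ and $Y_s\le CK(u)w$. Hence
$$\tfrac12K(u)^2\,\mathbb E_s\int_s^\rho|f''(Y)|\,dA\le CK(u)w+\frac\alpha u\,\mathbb E_s\int_s^\rho Y .$$
Combining this with (4.4) gives
$$\mathbb E_s\int_s^\rho X\le\big(\tfrac12+CD^{-2H}\big)\,\mathbb E_s\int_s^\rho Y+CD^{-2H}u^\alpha w .$$
Fix $D$ so that $CD^{-2H}\le\frac14$ and the bound in (4.2) is at most $\frac18$. By (4.3), $\mathbb E_s\int_s^\rho X\le Cu^\alpha w$. Markov's inequality and (4.2) prove (4.1).

**Step 2: approaching zero with bounded memory.** Put $h_k=6^{-\alpha k}$, $w_k=m(h_k)$ and $\tau_k=\tau(h_k)$. For large $k$ we have $w_k/7\le w_{k+1}\le w_k/5$. By (2.8),

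$$\sum_k(\tau_k/w_k)^\alpha<\infty. \tag{4.5}$$

Let $s_0=T/2$, let $k_0$ be large, and put $\varepsilon=w_{k_0}^\alpha$. Let $\Omega_0$ be the event that on $[0,s_0]$ the solution stays within $\varepsilon/2$ of the linear path from $x_0$ to $\varepsilon$. It has positive probability by Lemma 5.

On $\Omega_0$ we have $X_{s_0-r}\le2\varepsilon+x_0\min(r/s_0,1)$. Since $\pi_w(r)\le Cw^\alpha r^{-1-\alpha}$, this gives
$$g_{s_0}(w_{k_0})\le B_*w_{k_0}^\alpha,$$
where $B_*$ does not depend on $k_0$. We use Step 1 with $B=B_*+1$.

**Step 3: a branching recursion.** Set $B_{k_0}=B_*$ and $B_{k+1}=B_k+C_1(\tau_k/w_k)^\alpha$. The constant $C_1$, chosen below, depends only on $C_B$ and $H$. By (4.5), we can take $k_0$ so large that all $B_k\le B$. Call $t$ a *$k$-time* if $t<\zeta$ and $g_t(w_k)\le B_kw_k^\alpha$.

Suppose that $s$ is a $k$-time, that $\zeta>s+5w_k$, and that $\int_s^{s+5w_k}X\le C_Bw_k\tau_k^\alpha$. For $t\in[s+w_k,s+5w_k]$, comparing the kernels in (2.1) gives
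$$w_{k+1}^{-\alpha}\,g_t(w_{k+1})\le w_k^{-\alpha}g_s(w_k)+\frac C{w_{k+1}}\int_s^t(t-r)^{-\alpha}X_r\,dr .$$
The average of the last term over an interval of length $w_k$ is at most
$$Cw_k^{-1-\alpha}\int_s^{s+5w_k}X\le C_1(\tau_k/w_k)^\alpha,$$
which fixes $C_1$. So each of the intervals $[s+w_k,s+2w_k]$ and $[s+3w_k,s+4w_k]$ contains a $(k+1)$-time.

Fix $n\ge k_0$. Let $E_k(s)$ be the event that $s$ is a $k$-time, $\zeta>s+5w_k$, and $[s,s+5w_k]$ contains no $n$-time. We show by downward induction on $k\le n$ that $\mathbb P_s(E_k(s))\le\frac12$ for every bounded stopping time $s$.

For $k=n$ the event is empty. For $k<n$, let $s_1,s_2$ be the first $(k+1)$-times in the two intervals above, or their right endpoints if there are none. Outside the exceptional event in (4.1), $E_k(s)$ implies $E_{k+1}(s_1)\cap E_{k+1}(s_2)$. Since $s_1+5w_{k+1}\le s_2$, we have $E_{k+1}(s_1)\in\mathcal F_{s_2}$. Hence
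$$\mathbb P_s(E_k(s))\le\tfrac14+\big(\tfrac12\big)^2=\tfrac12 .$$

If $\zeta>s_0+5w_{k_0}$, then $X$, and hence $g$, has a positive lower bound up to that time. In that case there is no $n$-time in $[s_0,s_0+5w_{k_0}]$ for large $n$. Fatou's lemma gives
$$\mathbb P(\zeta\le s_0+5w_{k_0}\mid\Omega_0)\ge\tfrac12 .$$
Finally, $g_{s_0}\le x_0+\varepsilon$ on $\Omega_0$. By Lemma 4(b), the conditional probability of reaching $R$ by time $s_0+5w_{k_0}$ is $O(w_{k_0}^H)$. So for large $k_0$, with positive probability $S\le T$ and $X<R$ on $[0,S)$. Then $X_{S-}=0$ by Lemma 8. ∎

## 5. An infinite boundary with divergent integral

For a function $\hat\sigma(x)=x^{q/2}\ell(x)$ on $[1,\infty)$, with $\ell$ positive, nondecreasing and slowly varying, put
$$\tau_k=\big(2^k/\hat\sigma(2^k)\big)^{1/H},\qquad m_k=2^k\tau_k^{1-\alpha}=\ell(2^k)^{-(1-\alpha)/H}\qquad(k\ge0).$$
Then $4\le\tau_k/\tau_{k+1}\le C_0$ for some $C_0$, and $m_k$ is nonincreasing. The integral in (2.8) is finite exactly when $\sum m_k<\infty$. We use this notation in Sections 5 and 6.

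**Proposition 11.** *Let $X$ be a positive Volterra process with $|b_t|\le C(1+X_t)$ and $|\sigma_t|\le\hat\sigma(X_t\vee1)$, where $\ell\ge1$ and $\sum m_k=\infty$. Then almost surely $X$ is bounded on $[0,\zeta\wedge T)$ for every $T$.*

*Proof.* Let $\Omega_0=\{\zeta\le T,\ \sup X=\infty\}$. Put $u_k=\varepsilon\tau_k$, where $\varepsilon\le1$ is fixed below. On $\Omega_0$, call $k$ *light* if $C_*\bar g_\zeta(u_k)\le2^k$.

**Step 1: many indices are light.** Since $u_k$ decreases geometrically, Lemma 6 gives
$$\sum_ku_k^{1-\alpha}\bar g_\zeta(u_k)\le C\int_0^\infty\min(r^{-\alpha},r^{-1-\alpha})X_{\zeta-r}\,dr<\infty .$$
An index that is not light contributes at least $\varepsilon^{1-\alpha}m_k/C_*$ to this sum. But $\sum_i2^im_{2^{i+1}}=\infty$ by Cauchy condensation. So almost surely on $\Omega_0$, for infinitely many $n$, at least $n/2$ indices in $[n,2n)$ are light.

**Step 2: many fast upcrossings are unlikely.** Fix $n$ with $2^n\ge x_0$, a time $t\in u_{2n}\mathbb N\cap(0,T+1]$, and indices $n\le k_1<\dots<k_j<2n$ with $j=\lceil n/2\rceil$. For $s<t\wedge\zeta$ let
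$$G_s=\max_{0\le v\le t-s}g_s(v).$$
This process is continuous and adapted, and $G\ge X$. Set $\rho_0=0$ and
$$s_i=\inf\{s\ge\rho_{i-1}\vee(t-3u_{k_i}):G_s\le2^{k_i}\},\qquad\rho_i=\inf\{s\ge s_i:G_s\ge2^{k_i+1}\}.$$
Only times before $t\wedge\zeta$ are considered, and $\inf\emptyset=\infty$.

Write $k=k_i$. The interval $[s_i,\rho_i\wedge t\wedge\zeta)$ has length at most $3u_k$, and $X\le2^{k+1}$ on it. If $\rho_i<\infty$, then $\Delta(s_i,\rho_i)\ge2^k$. By Lemma 4(b), on $\{s_i<\infty\}$,
$$\mathbb P_{s_i}(\rho_i<\infty)\le C2^{-k}\big(\hat\sigma(2^{k+1})u_k^H+2^ku_k^\alpha\big)\le C\varepsilon^H,$$
with $C$ independent of $\varepsilon$. Thus $\mathbb P(\rho_j<\infty)\le(C\varepsilon^H)^{n/2}$ for small $\varepsilon$.

There are at most $C_\varepsilon C_0^{2n}2^n$ choices of $t$ and $(k_i)$. Fix $\varepsilon$ so small that the resulting union bounds are summable in $n$. Then almost surely, for all large $n$, every choice has $\rho_j=\infty$.

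**Step 3: light indices force fast upcrossings.** On $\Omega_0$, take a large $n$ as in Step 1, light indices $k_1<\dots<k_j$, and a grid point $t\in[\zeta,\zeta+u_{2n}]$. We show by induction that $\rho_i<\zeta$ for all $i\le j$.

If $\rho_{i-1}\ge t-3u_{k_i}$, then $s_i=\rho_{i-1}$, because $G_{\rho_{i-1}}\le2^{k_i}$. Otherwise, Lemma 7(a) provides $s\in[\zeta-2u_{k_i},\zeta-u_{k_i}]$ with $G_s\le2^{k_i}$. Since $s\ge t-3u_{k_i}$, we get $s_i\le s$. In both cases $s_i<\zeta$, and then $\rho_i<\zeta$ because $G$ is unbounded.

This contradicts Step 2, so $\mathbb P(\Omega_0)=0$. ∎

## 6. An infinite boundary with convergent integral

**Proposition 12.** *Under (A1)–(A3), if $e_+=\infty$ and $\Phi(\infty)<\infty$, then $\mathbb P(S\le T,\ X_{S-}=\infty)>0$ for every $T>0$.*

*Proof.* After a translation we may assume $e_-<0<x_0$. Let $\zeta$ be the minimum of $S$ and the hitting time of $0$. Choose a minorant $\hat\sigma$ of $\sigma$ on $[1,\infty)$ with $\sum m_k<\infty$. In particular $\ell(x)\to\infty$. Note also that $|b|\le C\sigma^2$ on $[0,\infty)$.

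**Step 1: starting from a high level.** Let $s=T/2$, let $\lambda$ be large, and put $w=\lambda^{-q}$, so that $\lambda w^{1-\alpha}=1$. By Lemma 5, the event
$$\Omega_0=\{\zeta>s,\quad X\le2\lambda\text{ on }[0,s],\quad X\ge\lambda\text{ on }[s/2,s]\}$$
has positive probability. On it define
$$\rho=\zeta\wedge(s+w)\wedge\inf\{t\ge s:A_t-A_s\ge1\}.$$
Since $\int_s^\rho(b/\sigma)^2(X_r)\,dr\le C$, Girsanov's theorem gives a measure $\mathbb Q$, equivalent to $\mathbb P(\cdot\mid\Omega_0)$, under which $Z$ has no drift on $[s,\rho)$. We work under $\mathbb Q$. Constants do not depend on $\lambda$. For large $\lambda$, (2.1) gives

$$M_s(w)\le C,\qquad g_t(u)\ge c\lambda\quad\text{for }s-w\le t<\rho,\ \ w/C_0\le u\le w. \tag{6.1}$$

**Step 2: the quadratic variation is small.** We prove that

$$\mathbb E_{\mathbb Q}[A_\rho-A_s]\to0\qquad(\lambda\to\infty). \tag{6.2}$$

Let $\phi$ be a convex $C^2$ function with bounded derivative, such that $\phi=0$ on $(-\infty,\frac12]$ and $\phi''\ge1$ on $[1,4C_0]$. Put
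$$\phi_k(x)=\hat\sigma(2^k)^2\phi(2^{-k}x),\qquad u_k=D\tau_k,$$
where $D$ is a large constant fixed below. Let $k_0$ be the least $k$ with $u_k\le w$. Then $k_0\to\infty$ as $\lambda\to\infty$, and $u_{k_0}\ge w/C_0$. Define
$$V_t=\sum_{k\ge k_0}\int_0^{u_k}\phi_k(g_t(u))\,du .$$

Up to $\rho_n=\rho\wedge\inf\{t\ge s:X_t\ge n\}$, only finitely many terms are nonzero. Apply Itô's formula to $\phi_k(g_t(u))$ using (2.4), integrate over $u\in[\delta,u_k]$, and let $\delta\downarrow0$. The limit is justified because $K$ is locally square integrable. Up to a martingale increment,

$$dV_t=\sum_{k\ge k_0}\big[\phi_k(g_t(u_k))-\phi_k(X_t)\big]dt+\frac12\sum_{k\ge k_0}\Big[\int_0^{u_k}\phi_k''(g_t(u))K(u)^2du\Big]dA_t. \tag{6.3}$$

The sequence $2^{-k}\hat\sigma(2^k)^2$ at least doubles at each step. So the negative term in (6.3) is controlled by

$$\sum_{k\ge k_0}\phi_k(x)\le Cx\sum_{k\ge k_0,\ 2^k\le2x}2^{-k}\hat\sigma(2^k)^2\le C_2\,\sigma(x)^2, \tag{6.4}$$

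with $C_2$ independent of $D$.

For the last term in (6.3), note that $2^{k_0}=m_{k_0}\tau_{k_0}^{\alpha-1}\le C_Dm_{k_0}\lambda=o(\lambda)$. By (6.1), for large $\lambda$ we have $g_t(u_{k_0})\ge2^{k_0+1}$ for all $t\in[s,\rho)$. Each curve $g_t$ is bounded, so there is $k=k(t)\ge k_0$ with
$$g_t(u_k)\ge2^{k+1},\qquad g_t(u_{k+1})<2^{k+2}.$$
Since $u^{-\alpha}g_t(u)$ is nonincreasing, $2^k\le g_t(u)\le4C_02^k$ for $u\in[u_k/2,u_k]$. Thus $\phi_k''(g_t(u))\ge\tau_k^{-2H}$ on this interval, and

$$\int_0^{u_k}\phi_k''(g_t(u))K(u)^2du\ge c_3\,\tau_k^{-2H}u_k^{2H}=c_3D^{2H}, \tag{6.5}$$

with $c_3$ independent of $D$. Fix $D$ so that $\frac12c_3D^{2H}\ge C_2+1$. Then (6.3)–(6.5) give $\mathbb E_{\mathbb Q}[A_{\rho_n}-A_s]\le\mathbb E_{\mathbb Q}V_{\rho_n}$.

On the other hand, $\phi_k(x)\le C2^k\tau_k^{-2H}x$, and $g_t(u)\le K(u)M_t(w)$ for $u\le w$. Since $\alpha-2H=1-\alpha$,
$$V_t\le CM_t(w)\sum_{k\ge k_0}2^k\tau_k^{\alpha-2H}=CM_t(w)\sum_{k\ge k_0}m_k .$$
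By (2.6) and (6.1), $\mathbb E_{\mathbb Q}M_{\rho_n}(w)\le C$. Letting $n\to\infty$ gives $\mathbb E_{\mathbb Q}[A_\rho-A_s]\le C\sum_{k\ge k_0}m_k$, which proves (6.2).

**Step 3: only explosion remains.** We show that each of the following three events has $\mathbb Q$-probability tending to zero as $\lambda\to\infty$.

*(i) $A_\rho-A_s=1$.* This is immediate from (6.2).

*(ii) $\rho=s+w<\zeta$.* In (2.5), the first term on the right is at least $c\lambda w$ by (6.1). By (6.2), the stochastic integral stopped at $\rho$ has $L^2$ norm $o(w^\alpha)=o(\lambda w)$. So outside an event of vanishing probability, (ii) implies $\int_s^{s+w}X\ge2aw$, where $a=c\lambda/4$. Then $\int_s^{s+w}X1_{X\ge a}\ge aw$. Since $\hat\sigma(x)^2/x$ is increasing,
$$1\ge A_\rho-A_s\ge w\,\hat\sigma(a)^2=c'\ell(a)^2 .$$
This is impossible for large $\lambda$.

*(iii) $X_t\le1$ for some $t\in[s,\rho)$.* On $[s,\rho)$, the process $Z-Z_s$ is a Brownian motion run with the clock $A-A_s\le1$. Let $\Xi$ be the Hölder constant of that Brownian motion on $[0,1]$. Apply Lemma 7(b) to $X$ killed at $\rho$, with $y=1$ and $u_0=w$. For large $\lambda$, every relevant interval on which $X\le C^*$ lies in $[s,\rho)$, and $Z$ has Hölder constant at most $C\Xi$ on it. Unless $C\Xi>c^*w^{-\kappa}$, which has vanishing probability, we get $g_{t-w}(w)\le2$. This contradicts (6.1).

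Outside these three events, $\rho=\zeta\le s+w\le T$ and $X>1$ on $[s,\zeta)$. Hence $\zeta=S$, and $X_{S-}=\infty$ by Lemma 8. For large $\lambda$ this has positive probability under $\mathbb Q$, and therefore under $\mathbb P$. ∎

## 7. Proofs of Theorem 1 and Corollary 3

We need one consequence of Proposition 9.

**Lemma 13 (comparison).** *Let $U$ be a Volterra process with $U_0>0$, whose coefficients satisfy $|b_t|+|\sigma_t|\le C_n|U_t|$ on each $[0,\zeta_n)$. Then $U>0$ on $[0,\zeta)$.*

*Proof.* Kill $U$ at the minimum of $\zeta_n$ and its first zero, and apply Proposition 9 with constant $\ell$. ∎

**Proof of Theorem 1.** By translation and the symmetry $X\mapsto-X$, it suffices to treat $e=e_-=0$ and $e=e_+=\infty$. Part (b) is given by Propositions 10 and 12.

For (a) with $e_-=0$, Lemma 8 shows that if $S<\infty$ and $0$ is a limit point, then it is the limit. The path then stays below some rational $R<e_+$. Apply Proposition 9 to $X$ killed at $R$. Its drift condition follows from (A1) and (A2).

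For (a) with $e_+=\infty$ and $e_-$ finite, translate $e_-$ to $0$ and apply Proposition 11.

It remains to treat $I=\mathbb R$ with $\Phi(\infty)=\infty$. Here $X$ need not be bounded below, so we dominate it by a positive process. Let $\tilde\sigma$ be the piecewise linear interpolation of $\sigma$ at the integers. It is locally Lipschitz and comparable to $\sigma$. Let $Y$ be the maximal solution, driven by $W$ and started at $\lambda>\max(x_0,1)$, of the Volterra equation with drift and diffusion coefficients
$$y\mapsto1_{t<S}\,\frac{b(X_t)}{1+|X_t|}\,(1+|y|),\qquad y\mapsto1_{t<S}\,\frac{\sigma(X_t)}{\tilde\sigma(X_t)}\,\tilde\sigma(y).$$
These are locally Lipschitz in $y$, uniformly in $(t,\omega)$, and they equal $b(X_t)$ and $\sigma(X_t)$ at $y=X_t$. By Lemma 13, $Y>X$ as long as both are defined.

Kill $Y$ at zero, and let $\zeta,Z,N,A,\beta,g$ now refer to $Y$. It suffices to show that $\mathbb P(\zeta\le T)\to0$ as $\lambda\to\infty$, since on $\{\zeta>T\}$ the process $X$ is bounded above on $[0,S\wedge T)$.

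With probability tending to one, all of the following hold:

- $N>-\lambda^2$ on $[0,T\wedge\zeta)$, by Lemma 6 and Markov's inequality.
- $\beta$ hits $-\lambda^2$ before time $\lambda^5$, so that $A_{T\wedge\zeta}\le\lambda^5$.
- $\beta$ has Hölder constant at most $\lambda^{\kappa/4}$ on every subinterval of $[0,\lambda^5]$ of unit length. This follows from a union bound, because Brownian Hölder constants have all moments.

Suppose that these hold and that $\zeta\le T$. By Proposition 11, $Y$ does not explode at $\zeta$, so $Y_t\le1$ for some $t<\zeta$. For large $\lambda$, Lemma 7(b) applies with $y=1$ and $u_0=\lambda^{-1/2}$, and gives $g_{t-u_0}(u_0)\le2$. But (2.3) gives $g_{t-u_0}(u_0)\ge c\lambda u_0^\alpha\to\infty$. This contradiction proves (a).

On $\{S<\infty\}$ some endpoint is a limit point of $X$, so the final equivalence follows from (a) and (b). ∎

**Proof of Corollary 3.** The coefficients are locally Lipschitz on $(0,\infty)$. So for $x_0>0$ there is a unique strong solution $X^{x_0}$ up to its exit time from $(0,\infty)$. By Theorem 1 this time is infinite, which proves the claims for $x_0>0$.

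Now let $X$ be any continuous solution started at $0$, and let $X^\varepsilon$ be driven by the same Brownian motion. For $y\in[1/n,n]$ and $|x|\le n$, we have $|\sigma(y)-\sigma(x)|\le C_n|y-x|$. Since $X^\varepsilon$ never leaves $(0,\infty)$, Lemma 13 shows that $U=X^\varepsilon-X$ is positive for all time.

The drift of $U$ is at most $CU$ in absolute value. Lemma 6 with $a=0$ therefore gives $\mathbb E|X_t^\varepsilon-X_t|\le C_T\varepsilon$ for $t\le T$. Hence $X_t=\lim_{\varepsilon\downarrow0}X_t^\varepsilon$ in probability. The right side depends only on $W$, so any two continuous solutions coincide. ∎
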